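# Long-range order at positive temperature from a tile Hamiltonian for decagonal quasicrystals

Claude

*Autonomous unpublished manuscript*

**Abstract.** Henley, Mihalkovič and Widom reduced the energetics of $d$(AlNiCo) to a Hamiltonian for stacked Hexagon-Boat-Star tilings, with a corner energy $c_{72}$ and a stacking-flip energy $E_{\rm sf}$. They left the long-range order to be inferred from simulation. I add the Penrose arrow energy $J$ and prove that, if $J>2|c_{72}|$ and $E_{\rm sf}>0$, the stack is a quasicrystal at low positive temperature. Every Penrose tiling gives an equilibrium state with bounded phason fluctuations, Bragg peaks, and bounded diffuse scattering. The order survives up to a temperature that falls only logarithmically as either coupling is weakened. Such a phase was previously known from Monte Carlo work, and the bound exceeds the accompanying estimate of its transition temperature at strong anisotropy. When NiNi/AlCo substitution is sufficiently cheap, any $J>0$ suffices, whatever $c_{72}\ge0$.

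## I. Introduction

The aim of this paper is to derive three-dimensional quasiperiodic order from a tile Hamiltonian by proof. The starting point is the total-energy study of "basic Ni" $d$(AlNiCo) [1,2]. There, pair potentials led to a decorated Hexagon-Boat-Star (HBS) tiling, with a cost $c_{72}=0.218$ eV for each $72^\circ$ corner and a cost $E_{\rm sf}$ for each flip between adjacent bilayers. Ref. [1] singles out Penrose matching rules as the route to energetic stabilization, but does not determine the long-range order.

It was later found that the corner term alone does not favor quasiperiodicity [3], and that the same potentials generate Penrose arrows in an Al-Co model on HBS tiles [4]. A quasiperiodic ground state does not settle the question, since a single Penrose layer is believed to lose its order at any $T>0$.

For stacks, Jeong and Steinhardt found a low-temperature "locked" phase by simulation [5]; see also [6]. They estimated its transition temperature as the geometric mean of the intralayer and interlayer energies. The published theorems known to me concern specially constructed lattice models, with infinite-range interactions in three dimensions [7] or finite-range interactions in four [8].

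The usual Peierls argument fails here. Flipping a row of $n$ hexagons (a "worm") in $n$ successive layers costs an energy of order $n$, but moves $n^2$ tiles. Small thermal defects might then supply a free energy of order $n^2$ in favor of the flip. I show that symmetry and inflation prevent this on every scale.

Several tools are borrowed:

- Defects are grouped by the multiscale rule of Refs. [9,10], and erased smallest first, as in error correction for tilings [11].
- Lemma 4 is a quantitative form of Miękisz's strict boundary condition for symmetric perturbations [12]. It reflects the symmetric part of the Penrose cohomology [13].
- Birth-and-death dynamics of contours comes from Ref. [14].

## II. Tiling model and result

A *layer* is an edge-to-edge tiling of the plane by arrowed Penrose rhombi of unit edge. In each rhombus two double arrows point to one corner, the *pole*. This is a $72^\circ$ corner of the fat rhombus and a $144^\circ$ corner of the thin one. The other two edges carry single arrows, which leave their common corner in the fat rhombus and enter it in the thin one.

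Double arrows must match. The rhombi around each pole then merge into an H, B or S tile. An edge whose two single arrows disagree is a *mismatch*. A layer without mismatches is a Penrose tiling.

A *flip* retiles a hexagon of three rhombi, keeping the double arrows matched. There are two kinds:

- A thin flip moves the pole of an H tile.
- A fat flip acts where a thin rhombus fills a $216^\circ$ corner of a B or S tile. It converts BH↔HB, SB↔BS or SH↔BB.

Each flip reverses the single arrows on two opposite edges of its hexagon, and leaves the other four boundary arrows alone.

A *stack* has one layer for each integer height, and successive layers differ by flips of non-overlapping hexagons. Distances in $\mathbb R^2\times\mathbb Z$ are Euclidean. The Hamiltonian is

$$\mathcal H=c_{72}N_{72}+E_{\rm sf}N_{\rm sf}+JN_{\rm mm}.\tag{1}$$

Here $N_{72}$ counts $72^\circ$ corners of HBS tiles, $N_{\rm sf}$ counts flips of both kinds between layers, and $N_{\rm mm}$ counts mismatches. The first two terms are those of Ref. [1], with NiNi on every supertile edge and with the poles of H tiles retained. For $c_{72}=0$ the energies are those of Ref. [5].

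For a Penrose tiling $P$, I also write $P$ for the stack of identical copies. With the origin at a vertex of $P$, vertices lie in $\mathbb Z[\zeta]$, where $\zeta=e^{2\pi i/5}$. The map $\zeta\mapsto\zeta^2$ gives their perpendicular-space coordinates. The phason field $w_X$ of a stack $X$ interpolates these affinely on each rhombus.

Set $k_B=1$ and define

$$J'=J-2|c_{72}|,\qquad A=\max(J',E_{\rm sf}),\qquad L=1+\frac{A}{\min(J',E_{\rm sf})},\qquad \eta=e^{-A/2T}.$$

**Theorem 1.** *There are absolute constants $C_*$ and $C$ with the following property. Suppose $J'>0$, $E_{\rm sf}>0$ and*

$$0<T\le\frac{A}{C_*\ln L}.\tag{2}$$

*Then for every Penrose tiling $P$ there is an infinite-volume Gibbs state of (1) in which:*

*(a) For every point $x$, the tiles within unit distance of $x$ differ from those of $P$ with probability at most $\eta$. Also $\langle|w_X(x)-w_P(x)|^2\rangle\le\eta$.*

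*(b) If $f,g\in[0,1]$ depend on the tiles within distance 10 of $x$ and $y$ respectively, then $|\langle fg\rangle-\langle f\rangle\langle g\rangle|\le\eta\,(1+|x-y|)^{-4}$.*

*(c) Decorate the tiles with atoms by a fixed rule, with tile form factors of modulus at most 1. Let $\hat\rho_V(\mathbf q)$ be the scattering amplitude of the tiles with poles in a cube $V$ centered at the origin. The Bragg amplitude $\lim\langle\hat\rho_V(\mathbf q)\rangle/|V|$ exists, vanishes off the reciprocal module of $P$, and is within $C\eta$ of its value in $P$. The diffuse intensity ${\rm Var}\,\hat\rho_V(\mathbf q)/|V|$ is at most $C\eta$ for all $\mathbf q$ and $V$.*

By (a), different tilings give different states, and no state is periodic in the plane. By (c), each Bragg peak of the ideal structure is present at low enough $T$, and has no divergent diffuse wings. The case of variable occupancy is Theorem 2 in Sec. VI.

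## III. Inputs: Penrose geometry and constraints

Below, $C$ is an absolute constant and $K$ is a quantity of the form $L^C$. Both may grow from line to line, and $K$ absorbs $C$ because $L\ge2$. Put $\beta=1/T$ and $\delta=4e^{1-\beta A}$. For large $C_*$, condition (2) gives $K\delta\ll\eta\ll1$ for each of the finitely many $K$ that occur.

### Facts about Penrose tilings

Cut each rhombus along its axis through the pole into two *triangles*. Let $\tau$ be the golden ratio. I use three known facts.

**(P1) Composition** [15]. The triangles of a Penrose tiling group uniquely into $\tau$ times larger ones, which again form a Penrose tiling. The rule has bounded range and commutes with isometries. Up to isometry there are two level-$n$ supertiles. Their numbers of fat and thin triangles are the rows of $\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)^n$.

**(P2) Border forcing** [16]. For some fixed $n_0$, a supertile of level $n+n_0$ determines all level-$n$ supertiles touching it.

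**(P3) Ammann bars** [15,17]. The rhombi carry line segments that join into straight lines, and these lines determine the tiling. By compactness, they do so within a bounded range.

Also by compactness, a mismatch-free disk of sufficiently large fixed radius has a core, of any prescribed fixed radius, that occurs in a Penrose tiling. So these facts apply inside mismatch-free regions. Each composition loses a margin proportional to the current tile size, and the margins sum geometrically. This gives two local statements.

**(P4)** There is a constant $C_0$ such that each $r\ge1$ has a level $n$, with $\tau^n\le C_0r$, as follows. If no mismatch in its layer is within $C_0r$ of a triangle, that triangle lies in a level-$n$ supertile, found from the tiles within that distance. Distinct such supertiles do not overlap. Each determines the tiles within distance $r$ of itself, and these lie within $C_0r$ of the triangle.

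**(P5)** Let $d$ exceed an absolute constant. Suppose two layers have no mismatch in a disk of radius $5d$, and agree between radii $2d$ and $3d$. Then they agree inside radius $2d$. Indeed, the Ammann lines near the inner disk run straight through the annulus, so the two layers have the same lines there.

### The corner term

Retiling a bounded region conserves the numbers $N_{\rm fat}$ and $N_{\rm thin}$ of rhombi, because their areas have irrational ratio.

The corners of HBS tiles are of four types:

| Corner | Angle | Arrows | In H | In B | In S |
|---|---|---|---|---|---|
| tip | $72^\circ$ | both out | 2 | 3 | 5 |
| reflex | $216^\circ$ | both in | 0 | 2 | 5 |
| sink | $144^\circ$ | both in | 2 | 1 | 0 |
| through | $144^\circ$ | one of each | 2 | 2 | 0 |

Let $Q(v)$ be the number of reflex corners minus the number of sinks at a vertex $v$ (a similar count appears in [4]). The tiles H, B, S contain 2, 1, 0 thin rhombi, so the table gives

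$$N_{72}=2N_{\rm thin}+\sum_vQ(v).\tag{3}$$

At a vertex with a reflex corner, the remaining $144^\circ$ holds a sink, a through corner, or two tips. The last two cases force a mismatch at $v$. At any other vertex there is a tip, and each sink is next to a tip, which forces a mismatch on their common edge. Hence $|Q(v)|$ is at most the number of mismatches at $v$.

The same inspection shows that a mismatch-free vertex consists of a reflex corner and a sink, or a tip and two through corners, or five tips.

Suppose a perfect bounded region of a stack is retiled, creating $m$ mismatches and $m'$ flips. By (3), $|\Delta N_{72}|\le2m$, so

$$\Delta\mathcal H\ge J'm+E_{\rm sf}m'.\tag{4}$$

### Defects and chains

Place a *defect* of weight $J'/A$ at the midpoint of each mismatch. Place one of weight $E_{\rm sf}/A$ at the center of each flipped hexagon, in the lower layer. All weights lie between $1/L$ and 1.

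The flips between two given layers form *chains*, in which successive hexagons share a reversed edge. A chain advances across parallel edges, so it cannot close. At an end, only one of the two arrows on the last edge is reversed. That edge is therefore a mismatch in one of the two layers.

Given the lower layer, a chain is fixed by its first flip, its direction and its length. To see this, consider the rhombus across a reversed edge. If it is thin, the next hexagon is centered at its pole. If it is fat, the next hexagon is centered at the head of its other single arrow.

Put $R=10L$. Then:

**(W)** *The defects within distance $R$ of any defect have total weight at least 1.*

If $A=E_{\rm sf}$, a flip has weight 1, and a mismatch either persists for $\lceil L\rceil$ layers or meets a flip. If $A=J'$, a mismatch has weight 1, and the chain of a flip either continues for $\lceil L\rceil$ steps or ends at a mismatch.

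## IV. Defect clusters

Fix a large absolute constant $M\ge300$ and let $\ell_k=MLk^3$. The *size* $|\gamma|$ of a finite set of defects is the integer part of its weight, or 1 if that is larger. Two sets are *close* if

$${\rm dist}(\gamma,\gamma')\le\ell_{\min(|\gamma|,|\gamma'|)}.$$

Given finitely many defects, start from single defects and unite close sets until no two are close. The final sets are the *clusters*.

Call a set *bound* if it can be built by such unions. In any partition with no two parts close, each bound set lies in one part, by induction on its construction. So the clusters form the unique partition into bound sets no two of which are close.

**Lemma 1.** *A cluster of size $k$ has diameter at most $\ell_k/6$ and is covered by $k$ balls of radius $2R$. Given a unit ball, there are $K^k$ sets, each a union of $k$ balls of radius $3R$, such that every size-$k$ cluster meeting that ball, in any stack, lies in one of them.*

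*Proof.* First unite all defects linked by steps of length at most $R$, and call the results grains. In a grain $g$ choose a maximal set of *nodes* with mutual distances above $2R$. By (W), there are at most $|g|$ nodes. Their $2R$-balls cover $g$, and they can be joined by links of length at most $5R$. Thus ${\rm diam}\,g\le5R|g|\le\ell_{|g|}/6$.

Each later union, of sizes $i\ge j$, has size at least $i+j$. Its diameter is at most

$$(\ell_i+\ell_j)/6+\ell_j\le\ell_{i+j}/6,$$

since $3ij(i+j)\ge6j^3$. Record this union by a link of length at most $\ell_j+4R$ between two nodes.

By induction, the number of unions with $j\ge s$ is at most $\max(0,k/s-1)$. Therefore $\sum\ln j\le\int_1^\infty k\,s^{-2}ds=k$.

Round the nodes to $\mathbb Z^3$. They form a tree with at most $k$ vertices, whose link vectors $\mathbf n$ satisfy $\prod(1+|\mathbf n|)\le K^k$. There are at most $4^k$ rooted tree shapes and $K$ positions for the root. The number of choices of link vectors is at most

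$$K^{4k}\Big[\sum_{\mathbf n\in\mathbb Z^3}(1+|\mathbf n|)^{-4}\Big]^k,$$

and the sum converges. ∎

The next lemma is where the third dimension is used.

**Lemma 2.** *Let $\gamma$ be a cluster of size $k$ in a stack $Y$, farther than $\ell_k$ from all other defects. There is a unique stack $Y-\gamma$ that has the same defects except $\gamma$, and differs from $Y$ only within $\ell_k/3$ of each point of $\gamma$. Moreover $\mathcal H(Y)-\mathcal H(Y-\gamma)\ge Ak$.*

*Proof.* Take $x\in\gamma$ and $d=\ell_k/6$. Consider the vertical cylinder centered at $x$, of radius $5d$ and half-height $\lfloor d\rfloor+1$. Its only defects are those of $\gamma$, which lie within distance $d$ of $x$.

Its layers therefore agree between radii $d+2$ and $5d-2$, and its two end layers have no mismatch. By (P5), the end layers also agree inside. Copy the bottom layer into all the others inside radius $d+2$. This erases $\gamma$ and changes nothing farther than $2d$ from $x$.

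A stack with no flips within $\ell_k$ of $x$ is determined, within $\ell_k/2$ of $x$, by a layer below that ball. This gives uniqueness and independence of $x$. The energy bound is (4). ∎

I call the inverse patch replacement an *insertion*, denote it also by $\gamma$, and write $Y+\gamma$ for the result. Let $x_\gamma$ be one of its defects.

**Lemma 3.** *In a given stack, at most $K^k$ insertions of size $k$ have a defect in a given unit ball.*

*Proof.* Choose the covering set of Lemma 1, of volume at most $Kk$. The weight of $\gamma$ is below $2k$, so it has fewer than $2kL$ flips.

It also has fewer than $2k$ chains. If $A=E_{\rm sf}$, it has fewer than $2k$ flips. If $A=J'$, it has fewer than $2k$ mismatches, each mismatch ends at most two chains, and each chain has two ends.

For each chain, specify the unit cell of its first flip, one of boundedly many flips and directions in that cell, and its length. The unordered list of starting data has at most $K^k$ values. So does the list of lengths, which has fewer than $2k$ entries with sum below $2kL$. These data reconstruct the new stack layer by layer from below. ∎

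## V. Method: summing out the clusters

Fix $P$ and a bounded region $\Lambda$. Let $\Omega_1$ be the finite set of stacks that equal $P$ outside a bounded set, and in which each cluster $\gamma$ is farther than $\ell_{|\gamma|}$ from the complement of $\Lambda$. Let $\Omega_k\subset\Omega_1$ consist of the stacks with no cluster of size below $k$. For large $k$, $\Omega_k=\{P\}$.

To compute averages, allow up to two *sources*. A source is a point together with a function $f_i\in[0,1]$ of the tiles within distance 10 of it. Put

$$W_1(X)=e^{-\beta[\mathcal H(X)-\mathcal H(P)]}\prod_i(1+f_i(X)).$$

The *data* in a ball are the tiles meeting it, its intersection with $\Lambda$, and the sources in it. Congruence of data refers to planar isometries, including reflections, and vertical translations.

An insertion of size $k$ into $Y\in\Omega_k$ is *allowed* if $Y+\gamma\in\Omega_k$. Whether a patch replacement is an allowed insertion depends only on the data within $2\ell_k$ of $x_\gamma$.

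By Lemma 2, the size-$k$ clusters of a stack in $\Omega_k$ can all be removed, and the removals act in well separated regions. So each stack in $\Omega_k$ is uniquely $X+\Gamma$. Here $X\in\Omega_{k+1}$, and $\Gamma$ is a set of allowed size-$k$ insertions into $X$ with mutual distances above $\ell_k$. Define

$$W_{k+1}(X)=\sum_\Gamma W_k(X+\Gamma).\tag{5}$$

### Symmetric interactions see only the defects

**Lemma 4.** *Let $r\ge\ell_1$. Let $F(t,X)$, with $|F|\le1$, depend only on the congruence class of the data within distance $r$ of the triangle $t$. An allowed insertion of size $k$ changes $\sum_tF(t,X)$ by at most $Cr^7k$.*

*Proof.* If $\ell_k\le Cr$, only $Cr^3$ terms change. We may therefore assume that all other defects, and the complement of $\Lambda$, are farther from the retiled region than any fixed multiple of $r$ needed below.

Call a triangle *good* if no defect, source or point outside $\Lambda$ is within $3C_0r$ of it. Near a good triangle all layers coincide. By (P4), its supertile determines the data seen by each triangle of that supertile.

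Hence the sum of $F$ over such a supertile takes one of two values, each at most $Cr^2$ in modulus. The matrix in (P1) has determinant 1 and entries at most $Cr^2$. So there are numbers $\alpha_1,\alpha_2$, of modulus at most $Cr^4$, such that

$$G=F-\alpha_1\mathbf 1_{\rm fat}-\alpha_2\mathbf 1_{\rm thin}$$

sums to zero over both kinds of supertile.

Since tile numbers are conserved, $\sum G$ and $\sum F$ change by the same amount. Supertiles of good triangles contribute zero to $\sum G$ in both stacks. Of the remaining triangles, those farther than $Cr$ from the retiled region contribute equally to both. The others lie within $3C_0r$ of $\gamma$ or of a source. By Lemma 1 there are at most $Ckr^3$ of them, and each contributes at most $Cr^4$. ∎

Say that $\psi(t,X)$ has *strength* $\varepsilon$ and *range* $\xi$ if $|\psi|\le\varepsilon$, and two values of $\psi$ differ by at most $\varepsilon e^{-r/\xi}$ whenever the data within distance $r$ are congruent. This is required across all choices of $P$, $\Lambda$ and sources. For $\xi\ge\ell_1$, the sum $\Psi=\sum_t\psi$ has two properties.

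First, an allowed insertion of size $k$ changes it by

$$|\Delta\Psi|\le C\varepsilon\xi^7k.\tag{6}$$

To prove this, let $\psi^{(m)}$ be the infimum of $\psi$ over all situations with congruent data within distance $m\xi$. Then $\psi=\psi^{(1)}+\sum_{m\ge1}(\psi^{(m+1)}-\psi^{(m)})$. The $m$th difference has modulus at most $\varepsilon e^{-m}$ and depends on data within $(m+1)\xi$. Apply Lemma 4 to each term.

Second, suppose one change of data is confined within $\xi$ of a point $x$, and another to distances at least $r$ from $x$. Their mixed difference obeys

$$|\Delta_1\Delta_2\Psi|\le C\varepsilon\xi^3e^{-r/4\xi}.\tag{7}$$

For triangles within $\max(r/2,2\xi)$ of $x$, pair the terms across the second change, or simply use $|\psi|\le\varepsilon$ if $r<4\xi$. For triangles at a larger distance $s$, pair them across the first change, obtaining at most $C\varepsilon e^{-s/\xi}$ each. Summing gives (7).

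### The induction

**Proposition 5.** *Let $\xi_k=8^k\ell_1$. There is $\varepsilon=K\delta$ such that, for every $k\ge1$ and $X\in\Omega_{k+1}$,*

$$W_{k+1}(X)=W_k(X)\,e^{\Psi_k(X)},\qquad\Psi_k=\sum_t\psi_k(t,X),$$

*where $\psi_k$ has strength $\varepsilon^k$ and range $\xi_k$. An allowed insertion of size $k$ multiplies $W_k$ by at most $\delta^k$.*

*Proof.* Assume the statement below $k$, and put $\lambda=\xi_{k-1}\ge\ell_k$. The only property of $\varepsilon$ to be used is

$$C\sum_{j\ge1}\varepsilon^j\xi_j^7\le1,\tag{8}$$

so the constants below do not depend on the eventual choice of $\varepsilon$.

*Step 1: one cluster.* For $Y\in\Omega_k$, let $\kappa(\gamma,Y)=W_k(Y+\gamma)/W_k(Y)$ if $\gamma$ is an allowed insertion of size $k$, and $\kappa=0$ otherwise. We have $W_k=W_1\exp\sum_{j<k}\Psi_j$, and the sources contribute a factor of at most 4. Lemma 2, (6) and (8) give

$$\kappa\le4e^{-\beta Ak}e^{k}\le\delta^k.\tag{9}$$

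If the data of $Y$ and $Y'$ agree within distance $r$ of $x_\gamma$, then

$$|\kappa(\gamma,Y)-\kappa(\gamma,Y')|\le(K\delta)^ke^{-r/4\lambda}.\tag{10}$$

For $r<4\lambda$ this follows from (9). For $r\ge4\lambda$, the insertion is allowed in both stacks or in neither, with the same energy and source factor. The function $\sum_{j<k}\psi_j$ has strength 1 and range $\lambda$. So (7) bounds the difference of the logarithms by $C\lambda^3e^{-r/4\lambda}$. Now use (9) and $\lambda\le K^k$.

*Step 2: definition of $\psi_k$.* Give $\Gamma$ the weight $s^{|\Gamma|}W_k(X+\Gamma)$, where $0<s\le1$ and $|\Gamma|$ is the number of insertions. Differentiating the logarithm of the total weight gives

$$\ln\frac{W_{k+1}(X)}{W_k(X)}=\sum_\gamma\int_0^1\langle\kappa(\gamma,X+\Gamma)\rangle_s\,ds.\tag{11}$$

Share the term for $\gamma$ equally among the triangles of $X$ that contain a defect of $\gamma$. This defines $\psi_k$ and commutes with isometries. By Lemma 3 and (9), $|\psi_k|\le(K\delta)^k$.

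*Step 3: range of $\psi_k$.* Compare two systems $X,X'$ whose data, after an isometry, agree within distance $r$ of a triangle $t$. Take $o\in t$, and identify insertions that are the same patch replacement.

The law of $\Gamma$ is the stationary law of a finite Markov chain in which $\gamma$ is born at rate $s\kappa(\gamma,X+\Gamma)$ and dies at rate 1. Couple the chains for the two systems so that births coincide as often as possible and common insertions die together. In a stationary state of the coupled chain, put

$$D(\gamma)=\big\langle|\kappa(\gamma,X+\Gamma)-\kappa(\gamma,X'+\Gamma')|\big\rangle.$$

A discrepancy at $\gamma$ is created at mean rate at most $D(\gamma)$ and is destroyed at rate at least 1. Its probability is therefore at most $D(\gamma)$.

Let $u(\gamma)=\max(0,r-|x_\gamma-o|)$. Around $x_\gamma$, the two stacks agree out to distance $u(\gamma)$, or to within $\ell_k$ of the nearest discrepancy if that is closer. So (10) yields

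$$D(\gamma)\le(K\delta)^k\Big[e^{-u(\gamma)/4\lambda}+\sum_{\gamma'}D(\gamma')\,e^{-|x_\gamma-x_{\gamma'}|/4\lambda}\Big].$$

Let $D_*=\max_\gamma D(\gamma)e^{u(\gamma)/8\lambda}$. We have $|u(\gamma)-u(\gamma')|\le|x_\gamma-x_{\gamma'}|$, and Lemma 3 gives $\sum_{\gamma'}e^{-|x_\gamma-x_{\gamma'}|/8\lambda}\le K^k$. Hence $D_*\le(K\delta)^k(1+D_*)$, and so $D_*\le2(K\delta)^k$.

The insertions assigned to $t$ number at most $K^k$ and have $u(\gamma)\ge r-\ell_k$. For $r\ge4\lambda$ they have the same shares in both systems. By (11), the two values of $\psi_k$ then differ by at most $(K\delta)^ke^{-r/8\lambda}$. For smaller $r$ this follows from Step 2.

Since $8\lambda=\xi_k$, we may take $\varepsilon=K\delta$ with the final $K$, which is independent of $k$. Condition (8) holds for large $C_*$. ∎

## VI. Three-dimensional order

### Proof of Theorem 1

Let $\mu_\Lambda$ be the probability proportional to $W_1$, without sources. Successive removal decomposes a stack into sets of insertions $\Gamma_1,\Gamma_2,\dots$. By (5) and (9), conditionally on all $\Gamma_j$ with $j>k$,

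$$\text{any }n\text{ specified insertions belong to }\Gamma_k\text{ with probability at most }\delta^{kn}.\tag{12}$$

*Part (a).* By Lemma 3, the probability $p_k$ that $\Gamma_k$ has a defect within $\ell_k$ of $x$ is at most $(K\delta)^k$. If none of these events occurs, the stack equals $P$ near $x$. Also $\sum p_k\le\eta$.

Phason fields have bounded gradient within a layer. Removing $\Gamma_k$ therefore changes $w(x)$ by at most $C\ell_k$, and only on the $k$th event. The root-mean-square displacement is at most $C\sum\ell_kp_k^{1/2}\le\eta^{1/2}$.

Only finitely many points of $\mathbb Z[\zeta]$ are bounded in both physical and perpendicular space. The laws of local patches are thus tight. A subsequence of the $\mu_\Lambda$, along growing cubes, converges to a state $\mu_P$ satisfying (a).

*The limit is a Gibbs state.* Fix a replacement of one bounded patch by another. The measure $\mu_\Lambda$ satisfies detailed balance for it, except on stacks $X\in\Omega_1$ that it takes out of $\Omega_1$. It suffices to show that these have vanishing probability.

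In that event a cluster of the new stack is too near the boundary. It must contain a new defect. Otherwise it would be a bound set of defects of $X$, and the cluster of $X$ containing it would also be too near. By Lemma 1, its size $n$ exceeds a threshold $n_\Lambda$ that diverges as $\Lambda$ grows.

The cluster lies in one of at most $C'K_1^n$ sets $U$ from Lemma 1, where $K_1=L^C$ and $C'$ depends on the patch. The defects of $X$ in $U$ have weight at least $n-C'$.

Let $N_U$ be the total weight of the clusters of $X$ that meet $U$, and put $e^\theta=2eK_1$. A cluster of size $k$ has weight below $2k$. Expanding the product over clusters and using (12) for $k=1,2,\dots$ in turn gives

$$\langle e^{\theta N_U}\rangle\le\exp\Big[n\sum_k(K\delta e^{2\theta})^k\Big]\le e^n.$$

The exceptional probability is thus at most $C'e^{\theta C'}\sum_{n\ge n_\Lambda}2^{-n}$, which tends to zero. So $\mu_P$ satisfies the Dobrushin-Lanford-Ruelle equations.

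*Part (b).* The partition function with sources is $W_1(P)\exp\sum_k\Psi_k(P)$. Take the mixed difference of its logarithm with respect to sources $f$ at $x$ and $g$ at $y$. The factor $W_1(P)$ drops out, and (7) gives

$$\left|\ln\frac{\langle(1+f)(1+g)\rangle}{\langle1+f\rangle\langle1+g\rangle}\right|\le C\sum_k\varepsilon^k\xi_k^3e^{-|x-y|/4\xi_k}\le\frac{K\delta}{(1+|x-y|)^4}.$$

The ratio equals $1+{\rm Cov}(f,g)/\langle1+f\rangle\langle1+g\rangle$. This proves (b), uniformly in $\Lambda$.

*Part (c).* Write $\hat\rho_V$ as a sum over unit cells. Applying (b) to real and imaginary parts and summing gives the diffuse bound.

Next apply (7) with one source as the first change, and a distant change of $P$ or $\Lambda$ as the second. It shows that $\langle f\rangle$ converges as $\Lambda$ grows. It also shows that the limit is determined by the patch of $P$ within distance $r$ of the source, up to an error tending to zero uniformly as $r\to\infty$.

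Assign each tile to the triangle of $P$ containing its pole, sharing equally on boundaries. The mean amplitude assigned to a triangle, with its phase measured from that triangle, is then a uniform limit of functions of finite patches of $P$.

The occurrences of a finite patch form a regular model set. The Fourier averages of such a set exist and vanish off the reciprocal module [18]. Both properties pass to uniform limits. Finally, (a) bounds the change of the amplitude by $C\eta$. ∎

### Variable occupancy

Ref. [1] also lets a supertile edge carry AlCo in place of NiNi. Let this substitution cost $\nu\ge0$, with no coupling of occupations between layers. Let $N_{72}$ now count only the tips whose two edges both carry NiNi.

**Theorem 2.** *For this model and any $c_{72}\ge0$, there is a Gibbs state whose tiles satisfy Theorem 1(a,b), under the same hypotheses but with $J'=J-C(\nu+T)$. In particular, any $J>0$ and $E_{\rm sf}>0$ give order when $\nu$ and $T$ are small enough.*

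*Proof.* Join two HBS edges when they form a tip. The sum over occupations factorizes over the components of this graph. A component with $n$ edges has free energy between $-nT\ln2$ and $n\nu$.

By the list of mismatch-free vertices in Sec. III, the edges leaving such a vertex, if any, form a component with two or five edges. Let $n_2$ and $n_5$ count these components. Every other edge is within distance 2 of a mismatch. The free energy of an insertion is therefore still local and invariant under isometries.

Suppose the insertion creates $m$ mismatches. Up to errors $Cm$, the change in $2n_2$ is the change in the number of through corners, and the change in $n_2+5n_5$ is the change in the number of tips. By the table, both corner counts are linear combinations of $N_{\rm fat}$, $N_{\rm thin}$ and $\sum Q$. They change by at most $Cm$.

The occupation free energy thus changes by at most $C(\nu+T)m$, and (4) holds with the new $J'$. Locality, invariance and (4) are the only properties of $\mathcal H$ used in the estimates above. The detailed-balance argument applies to tiles and occupations jointly, because the restriction to $\Omega_1$ involves only tiles. ∎

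## VII. Discussion

The conditions on the couplings in Theorem 1 cannot be dropped. Suppose $c_{72}>2J$. Every reflex corner of $P$ is filled by a sink, and there are $\sqrt5$ boats per star, so some star meets a sink of an H tile. Flipping SH→BB there through many layers lowers the energy by $c_{72}-2J$ per layer. For $c_{72}>0$, the threshold on $J$ is thus right within a factor of 4.

If instead $E_{\rm sf}<0$, flipping a long worm in one layer has a bounded in-plane cost and gains $2|E_{\rm sf}|$ per hexagon. In both cases $P$ is not a ground state.

At strong anisotropy, the temperature $A/(C_*\ln L)$ exceeds the geometric mean $A/\sqrt{L-1}$ by an unbounded factor. The estimate of Ref. [5], drawn from moderate coupling ratios, therefore cannot extend to that regime. An interlayer coupling exponentially small in $J'/T$ already locks the stack, and so does a net matching energy $J'$ exponentially small in $E_{\rm sf}/T$.

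The bound has the same form as the critical temperature of an anisotropic planar Ising model, which is what one worm in a stack resembles. This suggests that it is optimal up to a constant, but I have not proved so.

The results have limits. The constant $C_*$ has not been evaluated, the tiles are rigid, and the cusp in the phason free energy conjectured in [5] is not derived. The Hamiltonian exactly as fitted in Ref. [1] has $J=0$ and is not covered. For $\nu\ll c_{72}$ and low $T$, Theorem 2 puts AlCo on more than half the edges, far more than at the basic-Ni composition.

Whether a real alloy lies in the locked regime thus depends on $J$ and on the sign of $E_{\rm sf}$, both of which total-energy calculations can supply. When they meet the conditions above, quasiperiodic order at low temperature follows without further simulation.
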